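\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\title{Primes of bad reduction for the space of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathfrak G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Br{Br}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We show that the cohomology of the space of smooth projective hypersurfaces of given degree and dimension is not locally constant over $\Spec\Z$. If the degree $d\geq 3$ is a power of a prime $\ell$, then constancy modulo $\ell$ fails at every prime $p\neq\ell$ as soon as the dimension is at least of the order $d\log p$. For arbitrary $d\geq 3$ and $p\nmid d-1$, we find moduli spaces of hypersurfaces with marked points whose Euler characteristics in characteristics $0$ and $p$ differ. In all these cases the discriminant complement has no normal crossings compactification over $\Z_p$.
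\end{abstract}

\section{Introduction and main results}\label{intro}

Fix integers $d\geq 3$ and $n\geq 1$, and put $N=n+1$. The forms of degree $d$ in $N$ variables make up an affine space over $\Z$. Let $U_{d,n}$ be the open subscheme of the forms that define smooth hypersurfaces in $\PP^n$.

Let $p$ be a prime, and let $\OO$ be a complete discrete valuation ring of characteristic $0$ with residue field $\overline\F_p$. For a scheme $Z$ over $\OO$ we write $Z_s$ for the special fibre and $Z_\eta$ for the geometric generic fibre. If $Z$ is separated and of finite type, then for every prime $\ell\neq p$ there is a specialisation map
\begin{equation}\label{sp}
H^*_c(Z_s,\F_\ell)\longrightarrow H^*_c(Z_\eta,\F_\ell).
\end{equation}
This map is an isomorphism if $Z$ has a \emph{good compactification}, that is, if $Z$ is the complement of a relative normal crossings divisor in a smooth proper $\OO$-scheme.

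For given $d$ and $n$, resolution of singularities over $\Q$ provides a good compactification of $U_{d,n}$ for all but finitely many $p$, but it does not say which primes are left out. The problem we consider is whether the exceptions are real. Does $U_{d,n}$ have good reduction at every prime, as the moduli stacks of curves do, or at least at every prime $p>d$? The answer turns out to be no.

\begin{theorem}\label{main}
Let $d\geq 3$ be a power of a prime $\ell$, and let $p\neq\ell$ be a prime. If
$$n\geq (d-1)\bigl(3\lfloor\log_2p\rfloor+1\bigr),$$
then the map (\ref{sp}) for $Z=U_{d,n}$ is not an isomorphism.
\end{theorem}

Thus the bad primes can be exponentially large. For cubics in $\PP^n$, every prime $p\neq 3$ below $2^{\lfloor (n+4)/6\rfloor}$ is bad.

Once points are marked, the phenomenon is visible with rational coefficients, and in every degree. Let $\kappa=(k_1,\ldots,k_a)$ be a sequence of non-negative integers. Denote by $M^\kappa_{d,n}$ the coarse moduli space of tuples $(X,D_1,\ldots,D_a)$ up to projective equivalence, where $X\subset\PP^n$ is a smooth hypersurface of degree $d$ and $D_i$ is an effective $0$-cycle of degree $k_i$ on $X$. We write $\chi_c$ for the $\ell$-adic Euler characteristic with compact supports; for a variety it does not depend on $\ell$.

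\begin{theorem}\label{pointed}
Let $d\geq 3$, and let $p$ be a prime that does not divide $d-1$. Let $e$ be the order of $1-d$ modulo $p$ if $p\nmid d$, and let $e=p$ if $p\mid d$. If $n+1$ is a sufficiently large multiple of $e$, then there exists $\kappa$ such that
$$\chi_c\bigl(M^\kappa_{d,n}\mbox{ over }\overline\F_p\bigr)\neq\chi_c\bigl(M^\kappa_{d,n}\mbox{ over }\C\bigr).$$
In particular, the rational Betti numbers of these two varieties differ.
\end{theorem}

\begin{corollary}\label{nocomp}
Under the hypotheses of either theorem, $U_{d,n}$ has no good compactification over $\OO$. Hence it has none over $\Z_p$, nor over the integers of a finite extension of $\Q_p$.
\end{corollary}

For cubics the two theorems together cover all primes. The smallest example we know is that of cubic sixfolds in characteristic $5$; see section \ref{sixfolds}.

Let us compare this with what was known. The Deligne--Mumford compactification of the moduli stack of curves is good over $\Z$ \cite{dm}. Compactifications of configuration spaces of points on a line, which correspond to $n=1$, are used in \cite{evw} to carry homological stability over to finite fields. For $n\geq2$, the cohomology of $U_{d,n}(\C)$ has been computed in some small cases \cite{vas} and in a stable range \cite{tommasi}. The arithmetic counterparts of these results, such as Bergstr\"om's counts of plane quartics \cite{berg} and Poonen's density of smooth hypersurfaces \cite{poonen}, are uniform in the characteristic, but they are proved by direct counting. When a point count is deduced from topology instead, as in Das's theorem on the universal cubic surface \cite{das}, finitely many unspecified characteristics have to be excluded. To our knowledge, no bad prime had been exhibited for any $U_{d,n}$ with $d\geq 3$. The theorems above show that in general such exclusions cannot be avoided.

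Both proofs rest on the principle that the cohomology of the whole discriminant complement remembers the hypersurfaces with symmetries. For Theorem \ref{main} we use Smith theory to pass to the fixed locus of a diagonal $\ell$-group. The group is chosen so that an open part of its fixed locus is the product of a torus and a hyperplane complement whose combinatorics depends on $p$. For Theorem \ref{pointed} we use the Lefschetz formula and an automorphism of order prime to $p$ that exists in characteristic $0$ but not in characteristic $p$.

Section \ref{prelim} collects the general tools. The two constructions occupy sections \ref{star} and \ref{klein}, and the theorems are deduced in section \ref{proofs}. Section \ref{discussion} contains examples, a consequence for Chow rings, and the questions that remain open.

\section{Notation and preliminaries}\label{prelim}

From now on $\ell\neq p$, and $U=U_{d,n}$ is regarded as a scheme over $\OO$. An automorphism of a hypersurface always means a projective linear one.

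\subsection{Specialisation}\label{spec}

Let $\pi\colon Z\to\Spec\OO$ be a separated scheme or Deligne--Mumford stack of finite type, and let $\FF$ be a constructible $\F_\ell$- or $\Q_\ell$-sheaf on $Z$. (For stacks we use the formalism of \cite{lo}.) The two stalks of $R\pi_!\FF$ are $R\Gamma_c(Z_s,\FF)$ and $R\Gamma_c(Z_\eta,\FF)$. Denote by $\Phi(Z,\FF)$ the cone of the specialisation map between them, and put $\Phi(Z)=\Phi(Z,\F_\ell)$. Thus (\ref{sp}) is an isomorphism if and only if $\Phi(Z)=0$. For a closed subscheme $Z'\subset Z$ there is a distinguished triangle
\begin{equation}\label{triangle}
\Phi(Z\setminus Z')\to\Phi(Z)\to\Phi(Z')\to .
\end{equation}

\begin{Prop}\label{good}
If $Z$ has a good compactification, then $\Phi(Z,\FF)=0$ for every lisse sheaf $\FF$ on $Z$.
\end{Prop}

This is standard. The generic points of the boundary have characteristic $0$, so $\FF$ is tamely ramified along the boundary. See \cite[XIII, 2.3]{sga1} and \cite[appendix to Th.\ finitude, 1.3.3 and 2.4]{sga45}.

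\begin{Prop}\label{descent}
Let $G$ be a split connected reductive group over $\OO$, let $\rho\colon Z\to{\mathcal Z}$ be a $G$-torsor over a separated Deligne--Mumford stack, and let $\FF$ be a lisse $\Q_\ell$-sheaf on $\mathcal Z$. If $\Phi(Z,\rho^*\FF)=0$, then $\Phi({\mathcal Z},\FF)=0$.
\end{Prop}

\begin{proof}
By the Bruhat decomposition, the cohomology of $G$ is constant over $\OO$. Since $G$ is connected, the sheaves $R^j\rho_!\Q_\ell$ are constant, with stalks $H^j_c(G_s,\Q_\ell)$. So there is a spectral sequence
$$H^i\Phi({\mathcal Z},\FF)\otimes H^j_c(G_s,\Q_\ell)\Rightarrow H^{i+j}\Phi(Z,\rho^*\FF).$$
The complex $\Phi({\mathcal Z},\FF)$ is bounded. If it were nonzero, the term with the largest $i$ and with $j=2\dim G_s$ would survive.
\end{proof}

\subsection{Smith theory}

The next statement is a relative form of P.\,A.~Smith's theorem on acyclic spaces. Sheaf-theoretic versions of Smith theory are developed in \cite{treumann}.

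\begin{Prop}\label{smith}
Let a finite $\ell$-group $\Gamma$ act on a quasi-projective $\OO$-scheme $Z$. If $\Phi(Z)=0$, then $\Phi(Z^\Gamma)=0$.
\end{Prop}

\begin{proof}
By induction along a central series we may assume that $\Gamma=\Z/\ell$. Consider (\ref{triangle}) for $Z'=Z^\Gamma$ as a triangle of complexes of $\F_\ell[\Gamma]$-modules.

The action on $Z\setminus Z^\Gamma$ is free. Hence $R\Gamma_c$ of each of its two fibres is a perfect complex of $\F_\ell[\Gamma]$-modules \cite[3.5]{dl}, and so is $\Phi(Z\setminus Z^\Gamma)$. As $\Phi(Z)=0$, the complex $\Phi(Z^\Gamma)$ is perfect too. Therefore $H^i(\Gamma,\Phi(Z^\Gamma))=0$ for $i\gg0$.

On the other hand, $\Phi(Z^\Gamma)$ is a complex of vector spaces with trivial action, so
$$H^i(\Gamma,\Phi(Z^\Gamma))=\bigoplus_jH^j\Phi(Z^\Gamma)\otimes H^{i-j}(\Gamma,\F_\ell).$$
Since $H^i(\Gamma,\F_\ell)\neq0$ for all $i\geq0$, this forces $\Phi(Z^\Gamma)=0$.
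\end{proof}

\subsection{Hyperplane arrangements modulo $p$}

Let $\mathcal A$ be a finite set of linear forms with integer coefficients, nonzero and pairwise non-proportional modulo $p$. Let $C({\mathcal A})$ be the open subscheme of the affine space over $\OO$ on which none of the forms vanishes. Write $b(Z)$ for the total dimension of $H^*_c(Z,\F_\ell)$.

\begin{Prop}\label{arr}
Suppose that some subset $B\subset\mathcal A$ is linearly independent over $\Q$ and dependent modulo $p$. Then $b(C({\mathcal A})_s)<b(C({\mathcal A})_\eta)$.
\end{Prop}

This is the monotonicity of Whitney numbers under weak maps of matroids, cf.\ \cite{lucas}. We include the short argument.

\begin{proof}
Work first over any algebraically closed field in which $\ell$ is invertible. By Poincar\'e duality we may use ordinary cohomology. Consider the Gysin sequence that relates an arrangement to the arrangements obtained by deleting a hyperplane $\{L=0\}$ and by restricting to it. By induction, the cohomology of the restricted complement is generated by Kummer classes of linear forms. A product of such classes is the residue of the corresponding product multiplied by the class of $L$. So the Gysin sequence splits into short exact sequences, and the induction continues.

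Thus $b$ satisfies the deletion--restriction recursion. It follows that, for any total order on $\mathcal A$, the number $b$ equals the number of subsets of $\mathcal A$ containing no broken circuit \cite[chapter 3]{ot}. Here a \emph{broken circuit} is a minimal dependent set with its least element removed.

A minimal dependent set $K$ over $\Q$ stays dependent modulo $p$, so it contains a minimal dependent set $K'$ modulo $p$. We have $K'\setminus\{\min K'\}\subset K\setminus\{\min K\}$. Hence every subset counted in characteristic $p$ is also counted in characteristic $0$.

Now choose the order so that $B$ is an initial segment. If $B$ contained $K\setminus\{\min K\}$, it would contain $K$. So $B$ is counted in characteristic $0$. It is not counted in characteristic $p$, where it is dependent.
\end{proof}

\subsection{Euler characteristics on the moduli stack}\label{stack}

Let $n\geq3$, and let $\MM=[\PP(U)/\PGL_N]=[U/(\GL_N/\mu_d)]$ be the moduli stack of smooth hypersurfaces. It is a separated Deligne--Mumford stack \cite{benoist}. Let $u$ be the universal hypersurface over $\MM$, and put $\HH=R^{n-1}u_*\Z_\ell$. This is a lisse sheaf, free of some rank $h$. By a \emph{tensor construction} $\tau$ we mean a tensor product of exterior powers.

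Let $k$ be the field of definition of one of the two geometric fibres. The orders of the automorphism groups of the points of $\MM_k$ are bounded. Suppose that $\ell$ divides none of them. Put $\GG=\GL_h(\F_\ell)$, and let $Y_k$ be the coarse space of the $\GG$-torsor over $\MM_k$ of bases of $\HH/\ell$. This is the moduli space with level structure, cf.\ \cite{jl}. Its points are the classes of pairs $(X,\beta)$, where $\beta$ is a basis of $H^{n-1}(X,\F_\ell)$. An element $\gamma\in\GG$ fixes such a class if and only if $\gamma$ is the matrix, in the basis $\beta$, of an automorphism of $X$.

Let $t_k(\gamma)$ be the alternating sum of the traces of $\gamma$ on the groups $H^i_c(Y_k,\Q_\ell)$. By \cite[3.2 and 3.3]{dl}, this is an integer, and
\begin{equation}\label{lefschetz}
t_k(\gamma)=\chi_c(Y_k^\gamma)\quad\mbox{if the order of $\gamma$ is invertible in $k$.}
\end{equation}
Let $\Br_\tau$ be the Brauer character of the $\GG$-module $\tau(\F_\ell^h)$. The following formula is a variant of one due to Deligne \cite{illusie}.

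\begin{Prop}\label{brauer}
For every tensor construction $\tau$ we have
$$\chi_c(\MM_k,\tau(\HH)\otimes\Q_\ell)=\frac1{|\GG|}\sum_\gamma t_k(\gamma)\Br_\tau(\gamma),$$
where $\gamma$ runs over the elements of $\GG$ of order prime to $\ell$.
\end{Prop}

\begin{proof}
Let $\sigma\colon Y_k\to Y_k/\GG$ be the map to the coarse space of $\MM_k$. The stabilisers in $\GG$ of the points of $Y_k$ have order prime to $\ell$, so the stalks of $\sigma_*\Z_\ell$ are projective $\Z_\ell[\GG]$-modules. Hence $R\Gamma_c(Y_k,\Z_\ell)$ is a perfect complex of $\Z_\ell[\GG]$-modules.

By the choice of $\ell$, the direct image of $\tau(\HH)$ on the coarse space is a flat $\Z_\ell$-sheaf, and its reduction modulo $\ell$ is $(\sigma_*\F_\ell\otimes\tau(\F_\ell^h))^\GG$. So the left-hand side is the Euler characteristic of $(R\Gamma_c(Y_k,\F_\ell)\otimes\tau(\F_\ell^h))^\GG$. For a projective module $P$ and any module $W$, the dimension of $(P\otimes W)^\GG$ is the average of the product of their characters \cite[\S18.1]{serre}. The formula follows.
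\end{proof}

\section{A fixed locus that is a hyperplane complement}\label{star}

In this section $p\nmid d$. Let $c\geq1$ be an integer with $c(d-1)\leq n$. Call one of the $N$ variables $x$, and call $c(d-1)$ of the others $y_{j,i}$, where $1\leq j\leq c$ and $1\leq i\leq d-1$. Put
$$w_j=x\,y_{j,1}\cdots y_{j,d-1}.$$

\subsection{The groups and their invariants}

For $I\subset\{1,\ldots,c\}$ let $\Gamma_I$ be the group of the diagonal matrices in $\mu_d^N$ that fix $w_j$ for all $j\in I$.

\begin{lemma}\label{inv}
The $\Gamma_I$-invariant monomials of degree $d$ are the $d$-th powers of the variables and the $w_j$ with $j\in I$.
\end{lemma}

\begin{proof}
A monomial is invariant if and only if its exponent vector is congruent modulo $d$ to that of $\prod_{j\in I}w_j^{\nu_j}$ for some integers $0\leq\nu_j<d$. The exponent of $y_{j,i}$ is then at least $\nu_j$, so $(d-1)\sum\nu_j\leq d$. As $d\geq3$, this gives $\sum\nu_j\leq1$. If the sum is $0$, the monomial is a $d$-th power. If $\nu_j=1$, it is divisible by $w_j$, and hence equal to it.
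\end{proof}

So the fixed scheme $F_I=U^{\Gamma_I}$ consists of the smooth forms
\begin{equation}\label{form}
f=\sum_vb_v\,v^d+\sum_{j\in I}a_jw_j,
\end{equation}
where $v$ runs over all variables. Let $F_I^\circ\subset F_I$ be the open part on which $a_j\neq0$ for all $j\in I$.

\subsection{The discriminant}

Take $I=\{1,\ldots,c\}$, and write $F^\circ$ for $F_I^\circ$. If all $b_v$ are nonzero, put
$$A_j=\frac{a_j^d}{(-d)^d\,b_x\,b_{y_{j,1}}\cdots b_{y_{j,d-1}}}.$$

\begin{lemma}\label{disc}
Over an algebraically closed field in which $d\neq0$, a form (\ref{form}) with all $a_j\neq0$ is smooth if and only if all $b_v$ are nonzero and
$$\sum_{j\in S}A_j\neq1\quad\mbox{for every nonempty }S\subset\{1,\ldots,c\}.$$
\end{lemma}

\begin{proof}
By Euler's formula, the singular points are the common zeros of the partial derivatives. Each $w_j$ vanishes to order at least $2$ at every coordinate point. So if $b_v=0$, the coordinate point of $v$ is singular. Assume from now on that all $b_v\neq0$.

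Take a nonzero vector at which all partial derivatives vanish. Let $z_j$ be the value of $a_jw_j$ at this vector, and put $z=\sum z_j$. The equations $v\,\partial f/\partial v=0$ say that
\begin{equation}\label{crit}
d\,b_x\,x^d=-z,\qquad d\,b_{y_{j,i}}\,y_{j,i}^d=-z_j,
\end{equation}
and that all remaining variables vanish. Hence the set $S=\{j\mid z_j\neq0\}$ is nonempty. It follows that $x\neq0$, and so $z\neq0$. Substituting (\ref{crit}) into $z_j^d=a_j^dw_j^d$ gives $z_j^d=A_j\,z\,z_j^{d-1}$. Thus $z_j=A_jz$ for $j\in S$, and summing over $S$ gives $\sum_{j\in S}A_j=1$.

Conversely, suppose that $\sum_{j\in S}A_j=1$. Choose $x$, and $y_{j,i}$ for $j\in S$, satisfying (\ref{crit}) with $z=1$ and $z_j=A_j$. Set the other variables to $0$. For $j\in S$ we have $(a_jw_j)^d=A_j^d$. After multiplying $y_{j,1}$ by a $d$-th root of unity we may assume that $a_jw_j=A_j$. The derivatives of $f$ with respect to the nonzero variables now vanish. So do the remaining ones, because for $j\notin S$ the monomial $w_j$ contains $d-1\geq2$ variables equal to $0$.
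\end{proof}

Let ${\mathcal A}_c$ be the following set of linear forms in $\xi_0,\ldots,\xi_c$:
$$\xi_0,\quad \xi_1,\ \ldots,\ \xi_c,\qquad \sum_{j\in S}\xi_j-\xi_0\quad(\varnothing\neq S\subset\{1,\ldots,c\}).$$
They are nonzero and pairwise non-proportional modulo every prime. On the torus with coordinates $a_j,b_v$ we may replace the coordinate $b_{y_{j,1}}$ by $A_j$ for each $j$. Putting $\xi_0=b_x$ and $\xi_j=b_xA_j$, we obtain from Lemma \ref{disc} an isomorphism of $\OO$-schemes
\begin{equation}\label{product}
F^\circ\cong\Gm^{\,n}\times C({\mathcal A}_c).
\end{equation}

\subsection{Encoding a prime}

Up to the sign of $\xi_0$, the set ${\mathcal A}_c$ is part of the resonance arrangement, whose universality was proved by K\"uhne \cite{kuhne}. We need only the following explicit instance.

\begin{lemma}\label{encode}
If $c=3\lfloor\log_2p\rfloor+1$, then ${\mathcal A}_c$ has a subset that is independent over $\Q$ and dependent modulo $p$.
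\end{lemma}

\begin{proof}
Put $t=\lfloor\log_2p\rfloor$, and write $p=\sum_{i\in E}2^i$ with $E\subset\{0,\ldots,t\}$. Rename the variables $\xi_1,\ldots,\xi_c$ as $u_0,\ldots,u_t$ and $v_i,v_i'$ for $0\leq i<t$. Consider the $c$ equations
$$u_i+v_i=0,\quad u_i+v_i'=0,\quad u_{i+1}+v_i+v_i'=0\quad(0\leq i<t),\qquad\sum_{i\in E}u_i=0.$$
The first $3t$ of them say that $u_i=2^iu_0$ and $v_i=v_i'=-2^iu_0$. The last one then reads $pu_0=0$. So the system has a nonzero solution modulo $p$, and none over $\Q$.

Each left-hand side has the form $\sum_{j\in S}\xi_j$. The required subset consists of $\xi_0$ and the $c$ corresponding forms $\sum_{j\in S}\xi_j-\xi_0$.
\end{proof}

\section{Automorphisms that disappear in characteristic $p$}\label{klein}

In this section $p\nmid d-1$, and $N$ is a multiple of the number $e$ of Theorem \ref{pointed}. Put $q=d-1$ and $\theta=-q$. By the choice of $e$,
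\begin{equation}\label{sum}
\theta^N\equiv1,\qquad 1+\theta+\cdots+\theta^{N-1}\equiv0\pmod p.
\end{equation}
Let $m$ be the largest divisor of $|\theta^N-1|/d$ that is prime to $p$. We call the variables $x_i$, with $i\in\Z/N$.

\subsection{Three numerical conditions}

Consider the following conditions on $N$.
\begin{itemize}
\item[(A)] There is a prime $r\mid m$ modulo which $\theta$ has order $N$.
\item[(B)] The only monomials $\prod x_i^{\alpha_i}$ of degree $d$ with $\sum\alpha_i\theta^i\equiv0\pmod m$ are the $x_i^qx_{i+1}$.
\item[(C)] $q^{N-1}+q+N<q^N-1$.
\end{itemize}

\begin{lemma}\label{large}
These conditions hold for all sufficiently large multiples $N$ of $e$.
\end{lemma}

\begin{proof}
Condition (C) is clear, since $q\geq2$. For large $N$, the Bang--Zsigmondy theorem \cite{zs} gives a prime $r$ modulo which $\theta$ has order $N$. If $N>e$, then $r\neq p$ and $r\nmid d$, so (A) holds.

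The largest power of $p$ dividing $\theta^N-1$ is $O(N)$, with a constant depending only on $d$ and $p$. Therefore $m>d\,q^{N-N/d}$ for large $N$.

Take a monomial as in (B). It involves at most $d$ variables, so two cyclically consecutive ones are at distance at least $N/d$. The congruence is preserved by cyclic shifts of the indices. We may therefore assume that $\alpha_0>0$ and that $\alpha_i=0$ for $N-N/d<i<N$. Then the integer $\sum_{i=0}^{N-1}\alpha_i\theta^i$ is less than $m$ in absolute value, so it is $0$. It follows that $q\mid\alpha_0$. As $2q>d$, we get $\alpha_0=q$. The one remaining factor $x_j$ satisfies $q+\theta^j=0$, so $j=1$.
\end{proof}

\subsection{The Klein hypersurface}

The Klein hypersurface is defined by the form $\sum_ix_i^qx_{i+1}$. Over $\C$, Gonz\'alez-Aguilera and Liendo \cite{gl} characterised it by the presence of an automorphism of large prime order, and we adapt their argument. That it becomes singular in certain characteristics is known; compare the hypotheses in \cite{lv}.

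\begin{Prop}\label{auts}
Assume (A) and (B), and let $k$ be an algebraically closed field.
\begin{enumerate}
\item If $k$ has characteristic $p$, then no smooth hypersurface of degree $d$ in $\PP^n_k$ has an automorphism of order $m$.
\item If $k$ has characteristic $0$, then there is exactly one such hypersurface, up to projective equivalence.
\end{enumerate}
\end{Prop}

\begin{proof}
Suppose that the smooth hypersurface $f=0$ has an automorphism of order $m$. Lift it to a matrix $g$ that fixes $f$. Then $g^m$ is a scalar root of unity, so the order of $g$ is finite and divisible by $m$. Replace $g$ by a power that has order exactly $m$ as a matrix. As $p\nmid m$, we may choose coordinates in which $g$ multiplies $x_i$ by some $\lambda_i$.

The coordinate points are not singular, so for every $i$ the form $f$ contains a monomial $x_i^qx_j$, possibly with $j=i$. For such a pair $\lambda_j=\lambda_i^\theta$. Hence the set of eigenvalues of $g$ is stable under raising to the power $\theta$.

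One of the eigenvalues, say $\lambda$, has order divisible by $r$. By (A), the elements $\lambda^{\theta^i}$ with $0\leq i<N$ are distinct, so they are all the eigenvalues. Number the variables so that $\lambda_i=\lambda^{\theta^i}$. Since $g$ has order $m$, so does $\lambda$. By (B) we now have
\begin{equation}\label{loop}
f=\sum_ia_ix_i^qx_{i+1},\qquad a_i\neq0.
\end{equation}
The homomorphism of tori $(t_i)\mapsto(t_i^qt_{i+1})$ has determinant $\pm(\theta^N-1)\neq0$, so it is surjective on $k$-points. Thus all forms (\ref{loop}) are projectively equivalent.

Let $k$ have characteristic $p$. By (\ref{sum}) we may take $a_i=\theta^{-i}$. At the point $(1,\ldots,1)$ we then have $f=\sum\theta^{-i}=0$ and $\partial f/\partial x_i=qa_i+a_{i-1}=0$. So every form (\ref{loop}) is singular, which proves the first assertion.

Let $k$ have characteristic $0$, and take $a_i=1$. At a common zero of the partial derivatives, the values $z_i=x_i^qx_{i+1}$ satisfy $z_{i-1}=\theta z_i$. Since $\theta^N\neq1$, they all vanish. If $x_{i-1}\neq0$, then $x_i=0$, and so $\partial f/\partial x_i=x_{i-1}^q\neq0$. Hence the Klein hypersurface is smooth.

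It is preserved by the matrices $\mathrm{diag}(\zeta^{\theta^i})$ with $\zeta^{\theta^N-1}=1$. Such a matrix is scalar exactly when $\zeta^d=1$. So these matrices give a cyclic group of automorphisms of order $|\theta^N-1|/d$, and this number is divisible by $m$.
\end{proof}

\begin{lemma}\label{faithful}
Assume (C). In characteristic $0$, a nontrivial automorphism of a smooth hypersurface $X\subset\PP^n$ of degree $d$ acts nontrivially on $H^{n-1}(X,\Q_\ell)$.
\end{lemma}

More general statements can be found in \cite{jl}.

\begin{proof}
Lift the automorphism to a non-scalar matrix $g$ of finite order that fixes the equation $f$ of $X$. Let $V_\lambda$ be the eigenspaces of $g$, and put $j_\lambda=\dim V_\lambda$. If $\lambda^d\neq1$, then $f$ vanishes on $V_\lambda$. If $\lambda^d=1$, then $f|_{V_\lambda}$ is smooth, because the differential of $f$ at a point of $V_\lambda$ vanishes on the other eigenspaces.

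A smooth hypersurface of degree $d$ in $\PP^{j-1}$ has Euler characteristic $j+(\theta^j-1)/d$. The automorphism acts trivially on the cohomology outside the middle degree. If it also acted trivially in the middle degree, the Lefschetz formula would give
$$\theta^N-1=\sum_{\lambda^d=1}(\theta^{j_\lambda}-1).$$
There are at least two eigenspaces, so the right-hand side is at most $q^{N-1}+q+N$ in absolute value. This contradicts (C).
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

Put $c=3\lfloor\log_2p\rfloor+1$. Then $c(d-1)\leq n$, so section \ref{star} applies. Suppose that $\Phi(U)=0$.

As $d$ is a power of $\ell$, every $\Gamma_I$ is an $\ell$-group. It is a constant group over $\OO$, since $p\nmid d$. Proposition \ref{smith} gives $\Phi(F_I)=0$ for all $I$. By Lemma \ref{inv}, the scheme $F_I$ is stratified by the $F_J^\circ$ with $J\subset I$. Using (\ref{triangle}) and induction on $|I|$, we get $\Phi(F^\circ_I)=0$ for all $I$. In particular, $b(F^\circ_s)=b(F^\circ_\eta)$.

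By (\ref{product}) and the K\"unneth formula, this means that $b(C({\mathcal A}_c)_s)=b(C({\mathcal A}_c)_\eta)$. This contradicts Proposition \ref{arr} and Lemma \ref{encode}.\qed

\subsection{Proof of Theorem \ref{pointed}}\label{proof2}

By Lemma \ref{large} we may assume (A), (B) and (C); nothing else about the size of $N$ will be used, apart from $n\geq3$. Choose $\ell\neq p$ that divides the order of no automorphism group in $\MM_s$ or $\MM_\eta$. We keep the notation of section \ref{stack}, writing $s$ and $\eta$ in place of $k$.

\begin{Prop}\label{differ}
There is a tensor construction $\tau$ such that
$$\chi_c(\MM_s,\tau(\HH)\otimes\Q_\ell)\neq\chi_c(\MM_\eta,\tau(\HH)\otimes\Q_\ell).$$
\end{Prop}

\begin{proof}
Take an automorphism of order $m$ of the Klein hypersurface $X$ in characteristic $0$. Let $\gamma\in\GG$ be its matrix in some basis of $H^{n-1}(X,\F_\ell)$. By Lemma \ref{faithful}, it acts on $H^{n-1}(X,\Z_\ell)$ with order $m$. As $\ell\nmid m$, the element $\gamma$ has order $m$ too.

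If $\gamma$ fixes a point $(X',\beta)$ of $Y_s$ or $Y_\eta$, then $X'$ has an automorphism of order divisible by $m$, and hence one of order $m$. By Proposition \ref{auts}, the set $Y_s^\gamma$ is empty, while $Y_\eta^\gamma$ is finite and nonempty. Since $p\nmid m$, formula (\ref{lefschetz}) gives
$$t_s(\gamma)=0,\qquad t_\eta(\gamma)>0.$$

The elements of $\GG$ of order prime to $\ell$ are the semisimple ones, and their conjugacy classes are determined by their eigenvalues. So the Brauer characters of the exterior powers of $\F_\ell^h$ separate these classes. The indicator function of the class of $\gamma$ is therefore a polynomial in these characters, that is, a linear combination of functions $\Br_\tau$. If the two Euler characteristics agreed for all $\tau$, Proposition \ref{brauer} would give $t_s(\gamma)=t_\eta(\gamma)$.
\end{proof}

Let $K=Ru_*\Q_\ell$. The space $M^\kappa_{d,n}$ is the coarse space of the quotient of a fibre power of the universal hypersurface by $S_{k_1}\times\cdots\times S_{k_a}$. By the K\"unneth formula, over either field,
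$$\chi_c(M^\kappa_{d,n})=\chi_c\bigl(\MM,\ \Sym^{k_1}K\otimes\cdots\otimes\Sym^{k_a}K\bigr).$$
Outside the middle degree, the cohomology sheaves of $K$ are constant and lie in even degrees. Let $\epsilon$ be their total rank; it depends only on $n$. In the Grothendieck ring of lisse $\Q_\ell$-sheaves we have
$$\sum_{j\geq0}[\Sym^jK]\,T^j=(1-T)^{-\epsilon}\Bigl(\sum_{i\geq0}[\Lambda^i\HH]\,(-T)^i\Bigr)^{(-1)^n}.$$
Hence every $[\Lambda^i\HH]$ is a polynomial in the $[\Sym^jK]$, and the polynomial is the same over both fields. So $\chi_c(\MM,\tau(\HH)\otimes\Q_\ell)$ is a linear combination of the numbers $\chi_c(M^\kappa_{d,n})$, with the same coefficients over both fields. By Proposition \ref{differ}, one of these numbers differs for $s$ and $\eta$. Finally, Euler characteristics are unchanged by extensions of algebraically closed fields, so $\eta$ may be replaced by $\C$.\qed

\subsection{Proof of Corollary \ref{nocomp}}

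Suppose that $U$ has a good compactification. In the situation of Theorem \ref{main}, this contradicts Proposition \ref{good} at once.

In the situation of Theorem \ref{pointed}, apply Proposition \ref{good} to the pullback of $\tau(\HH)\otimes\Q_\ell$ to $U$. The map $U\to\MM$ is a torsor under $\GL_N/\mu_d$. So Proposition \ref{descent} gives $\Phi(\MM,\tau(\HH)\otimes\Q_\ell)=0$ for all $\tau$, contrary to Proposition \ref{differ}.

A good compactification over the integers of a finite extension of $\Q_p$ would give one over a suitable $\OO$ by base change.\qed

\section{Discussion}\label{discussion}

\subsection{Some particular cases of Theorem \ref{main}}

The table gives the value of $n$ from which the theorem applies. We do not claim that these values are optimal.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
 & $p=2$ & $p=3$ & $p=5$ & $p=7$ & $p=11$ & $p=101$\\
\hline
$d=3$ & 8 & -- & 14 & 14 & 20 & 38\\
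$d=4$ & -- & 12 & 21 & 21 & 30 & 57\\
$d=5$ & 16 & 16 & -- & 28 & 40 & 76\\
\hline
\end{tabular}
\end{center}

\subsection{Cubic sixfolds in characteristic 5}\label{sixfolds}

Take $d=3$, $N=8$ and $p=5$. Then $e=4$ and $\theta^8-1=3\cdot5\cdot17$, so $m=17$. Conditions (A) and (C) hold.

To check (B), note that the powers of $-2$ modulo $17$ are $\pm1,\pm2,\pm4,\pm8$. The only solutions of $1+\alpha+\beta\equiv0$ in this set are $(\alpha,\beta)=(1,-2)$, $(-2,1)$ and $(8,8)$. All three correspond to monomials $x_i^2x_{i+1}$.

By section \ref{proof2}, the conclusions of Theorem \ref{pointed} and Corollary \ref{nocomp} hold for cubics in $\PP^7$ at $p=5$. Here we can say more. Let $\Gamma\cong\Z/17$ act with weights $(-2)^i$.

\subsubsection{Cohomology modulo 17}

The scheme $U^\Gamma$ has empty special fibre and nonempty generic fibre. By Proposition \ref{smith}, the map (\ref{sp}) for $U_{3,7}$ is not an isomorphism when $\ell=17$.

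\subsubsection{Chow rings}

Fulghesu and Vistoli \cite{fv} study the Chow ring of $[\PP(U_{d,n})/\GL_N]$ over fields of characteristic $0$ or greater than $d$. It is a quotient of $\Z[c_1,\ldots,c_N,H]$, where $H$ is the hyperplane class. Our example shows that the ideal of relations depends on the characteristic even in this range.

Indeed, pass to the diagonal torus, and let $t_i$ be the Chern roots. This replaces the ideal by its extension to $\Z[t_0,\ldots,t_7,H]$. Consider the point $H=0$, $t_i=(-2)^i$ modulo $17$.

In characteristic $0$ all relations vanish at this point, as one sees by restricting to the group $\Gamma$ of symmetries of the Klein cubic. In characteristic $5$ the linear span of the monomials $x_i^2x_{i+1}$ lies in the discriminant, so its equivariant class is a relation. This class is the product of the weights of all the other cubic monomials. By (B), it does not vanish at our point.

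\subsection{Open questions}

\begin{itemize}
\item Can the \emph{rational} Betti numbers of $U_{d,n}$ itself depend on the characteristic? Theorem \ref{main} concerns $\F_\ell$-coefficients, and Theorem \ref{pointed} needs marked points. Smith theory can only see primes $\ell$ that divide the order of a stabiliser. Over $\C$, by Gorinov's bound \cite[Theorem 2]{gorinov}, such a prime divides
$$\prod_{i=0}^n\bigl((-1)^{n-i}+(d-1)^{n-i+1}\bigr)(d-1)^i.$$
So large $\ell$ will require a different method.
\item Does $U_{d,n}$ have a bad prime for some $d$ when $n=2$ or $n=3$? Our constructions need many variables.
\item Does Theorem \ref{main} have an analogue for every $d$? The hypothesis on $d$ is used only to make $\Gamma_I$ a group of prime power order.
\end{itemize}

\section*{Index of notation}

\begin{tabular}{ll}
$d$, $n$, $N$, $U_{d,n}$, $\OO$, $Z_s$, $Z_\eta$, $M^\kappa_{d,n}$, $e$ & section \ref{intro}\\
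$\Phi$, $C({\mathcal A})$, $b(Z)$, $\MM$, $\HH$, $\GG$, $Y_k$, $t_k$, $\tau$ & section \ref{prelim}\\
$w_j$, $\Gamma_I$, $F_I$, $F_I^\circ$, $A_j$, ${\mathcal A}_c$ & section \ref{star}\\
$q$, $\theta$, $m$, (A), (B), (C) & section \ref{klein}
\end{tabular}

\end{document}
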